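\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{colonequals}
\usepackage{hyperref}
\hypersetup{colorlinks=true,urlcolor=blue,citecolor=blue,linkcolor=blue}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newenvironment{enumalph}{\begin{enumerate}[\upshape(a)]}{\end{enumerate}}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calO}{\mathcal O}
\newcommand{\fraka}{\mathfrak a}
\newcommand{\frakr}{\mathfrak r}
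\newcommand{\eps}{\varepsilon}
\newcommand{\SVP}{\mathrm{SVP}}
\newcommand{\CVP}{\mathrm{CVP}}
\newcommand{\SIVP}{\mathrm{SIVP}}
\newcommand{\GapSVP}{\mathrm{GapSVP}}
\newcommand{\GapCVP}{\mathrm{GapCVP}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}

\title{On ideal lattices in maximal orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ideal in the ring of integers of a number field is a Euclidean lattice under the canonical embedding. We show that these lattices are computationally as hard as arbitrary ones: any lattice can be approximated, in expected polynomial time and in the same dimension, by an ideal of a ring of integers $\Z[\sqrt[n]{m}]$. We also give a deterministic reduction to one explicit sequence of fields. In particular, the shortest vector problem for ideals of rings of integers is NP-hard under randomized reductions, even up to any constant factor.
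\end{abstract}

\maketitle

\section{Introduction}

Ideals of number rings are among the oldest examples of lattices, and the difficulty of finding short vectors in them is now a standard assumption in cryptography \cite{LPR,PR}. For arbitrary lattices, this problem is NP-hard under randomized reductions \cite{Ajtai,Khot}. Whether hardness survives the presence of a ring action is a question that goes back to Micciancio's work on cyclic lattices \cite{Micciancio}. In this article, we answer it for ideals in the full ring of integers of a number field.

\subsection*{Setup}

Let $K$ be a number field of degree $n$, with ring of integers $\calO_K$. We give $K_\R \colonequals K \otimes \R$ the \defi{canonical norm}, defined by $\|\alpha\|^2 = \sum_{\sigma \colon K \to \C} |\sigma(\alpha)|^2$. An \defi{ideal lattice} is a nonzero ideal $\fraka \subseteq \calO_K$ with this norm. For an algorithm, it is specified by a defining polynomial of $K$ and a $\Z$-basis of $\fraka$.

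It matters that the ring is $\calO_K$. Every full lattice in $K$ is a fractional ideal of \emph{some} order, namely its multiplier ring; see Bolboceanu--Brakerski--Sharma \cite{BBS} for the use of such orders in hardness reductions. But extending an ideal from an order to $\calO_K$ can change its shape completely.

Let $\Lambda$ and $\Lambda'$ be lattices and let $0<\eps<1$. A homomorphism $f \colon \Lambda \to \Lambda'$ is an \defi{$\eps$-similarity} of \defi{scale} $c>0$ if its $\R$-linear extension satisfies
\[ (1-\eps)c\|v\| \leq \|f(v)\| \leq (1+\eps)c\|v\| \qquad \text{for all $v \in \Lambda \otimes \R$.} \]
An algorithm is \defi{Las Vegas} if it uses random bits but its output is always correct.

\subsection*{Results}

We first allow the field to depend on the lattice.

\begin{theorem} \label{thm:thm1}
There is a Las Vegas algorithm that, given a rational Gram matrix of a lattice $\Lambda$ of rank $n \geq 2$ and a rational number $0<\eps<1$, computes the following in expected time polynomial in the length of the input:
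\begin{enumalph}
\item a squarefree integer $m>1$, with its factorization, such that $K=\Q(\sqrt[n]{m})$ has degree $n$ and $\calO_K=\Z[\sqrt[n]{m}]$; and
\item an ideal $\fraka \subseteq \calO_K$ and a bijective $\eps$-similarity $\Lambda \to \fraka$.
\end{enumalph}
\end{theorem}

Here $\eps$ is written in binary, so it may be exponentially small. It follows that the shortest vector, closest vector, and shortest independent vectors problems reduce to their restrictions to ideal lattices, with no change in the dimension or the approximation factor (Corollary \ref{cor:equiv}).

The closest earlier result that we know is the recent work of Martin \cite{Martin}. He establishes NP-hardness for ideals of orders $\Z[\lambda]$, where $\lambda$ is an eigenvalue of a symmetric integer matrix; these orders need not be maximal. To reach rings of integers, he relies on a conjecture about the proportion of symmetric matrices in a ball whose characteristic polynomial has squarefree discriminant or defines a maximal order \cite[Conjecture 4.1]{Martin}. He also notes that no classical polynomial time test for these properties is known \cite[Remark 4.2]{Martin}. Theorem \ref{thm:thm1} needs neither a conjecture nor a factoring algorithm. We bypass Martin's conjecture and do not prove it; unlike his fields, ours are not totally real when $n \geq 3$.

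Our approach comes from the work of Chari--Smertnig--Voight \cite{CSV} on integrally closed quadratic orders inside quaternion orders. They construct the commutative ring first, choosing its discriminant in congruence classes that make it fit locally, with a new prime factor that keeps it integrally closed \cite[\S 5]{CSV}. A basic local example is the Eisenstein element $\left(\begin{smallmatrix} 0 & 1 \\ \pi & 0\end{smallmatrix}\right)$ of an Eichler order \cite[\S 3]{CSV}. We use the $n \times n$ analogue of this element, a cyclic shift with weights $m_0,\dots,m_{n-1}$, and impose three independent conditions on the weights. A squarefree product makes the ring integrally closed. Congruences make it preserve a given sublattice. Nearly equal sizes make the canonical norm nearly the given one.

Next, we fix the fields in advance and remove the randomness, at the price of a larger degree. In section \ref{sec:fixed} we define a field $K_k=\Q(\sqrt[N]{m})$ of degree $N=k(k+1)(k+2)$ for each large odd integer $k$. The integer $m$ is computable deterministically in time $k^{O(1)}$, and $\calO_{K_k}=\Z[\sqrt[N]{m}]$.

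\begin{theorem} \label{thm:thm2}
There is a deterministic polynomial time algorithm that, given a basis of a lattice $\Lambda \subseteq \Z^n$ and an integer $R \geq 2$ in unary, computes an index $k$, an ideal $\fraka \subseteq \calO_{K_k}$, a homomorphism $f \colon \Lambda \to \fraka$, and a positive rational number $c^2$ such that:
\begin{enumalph}
\item $f$ is a $(1/R)$-similarity of scale $c$; and
\item every element of $\fraka \smallsetminus f(\Lambda)$ has distance at least $cR$ from the real span of $f(\Lambda)$.
\end{enumalph}
The index $k$ may be taken to depend only on the length of the input.
\end{theorem}

Combining this with known results for general lattices, we obtain the following.

\begin{corollary} \label{cor:hard}
Let $\gamma \geq 1$ be a constant. For ideals of the rings $\calO_{K_k}$, the problem $\GapSVP_\gamma$ is NP-hard under randomized reductions, and the problem $\GapCVP_\gamma$ is NP-hard under deterministic reductions.
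\end{corollary}

Our fields have large discriminant, and we prove nothing about cyclotomic fields: see Remark \ref{rmk:disc}.

\subsection*{Outline}

Section \ref{sec:background} collects definitions and the results that we quote. In section \ref{sec:ideals}, we attach ideals to factorizations of $m$. We prove Theorem \ref{thm:thm1} in section \ref{sec:same} and Theorem \ref{thm:thm2} in section \ref{sec:fixed}; these two sections are independent of each other. The consequences for complexity are drawn in section \ref{sec:hard}.

\section{Background} \label{sec:background}

For a nonzero integer $P$, we write $\omega(P)$ for the number of its prime divisors and $\rad(P)$ for their product. The space $\R^n$ has its standard norm, and matrices have the operator norm.

\subsection*{Lattice problems}

Let $\Lambda$ be a lattice of rank $n$, with minimum $\lambda_1(\Lambda)$, and let $\gamma \geq 1$. We consider three search problems.
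\begin{itemize}
\item $\SVP_\gamma$: find a nonzero vector of $\Lambda$ whose length is within a factor $\gamma$ of the least possible.
\item $\CVP_\gamma$: given $t \in \Lambda \otimes \Q$, find a vector of $\Lambda$ whose distance to $t$ is within a factor $\gamma$ of the least possible.
\item $\SIVP_\gamma$: find $n$ independent vectors of $\Lambda$ whose greatest length is within a factor $\gamma$ of the least possible.
\end{itemize}
In the promise problem $\GapSVP_\gamma$, we are also given a rational number $r^2>0$ and must distinguish $\lambda_1(\Lambda) \leq r$ from $\lambda_1(\Lambda)>\gamma r$. The problem $\GapCVP_\gamma$ is defined in the same way, using the distance from a target $t$ to $\Lambda$.

\begin{theorem}[Khot, Arora--Babai--Stern--Sweedyk] \label{thm:known}
Let $\gamma \geq 1$ be a constant. Then $\GapSVP_\gamma$ is NP-hard under randomized reductions, and $\GapCVP_\gamma$ is NP-hard under deterministic reductions. Both statements hold for instances with $\Lambda \subseteq \Z^n$ and with $r$ bounded by a polynomial in $n$.
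\end{theorem}

\begin{proof}
For $\GapSVP$, see Khot \cite{Khot}; the form stated here is given by a fixed tensor power of the instances in Haviv--Regev \cite[\S 3]{HR}. For $\GapCVP$, see the reduction from set cover in \cite{ABSS}.
\end{proof}

\subsection*{Algorithms}

Primality can be decided in deterministic polynomial time \cite{AKS}. The Smith normal form of an integer matrix, with its transformation matrices, can be computed in deterministic polynomial time \cite{KB}. Finally, given $M \geq 1$, one can sample a uniformly distributed integer in $[1,M]$ \emph{together with its factorization} in expected time polynomial in $\log M$: see Bach \cite{Bach} and Kalai \cite{Kalai}.

\subsection*{Sieving}

We use the following case of the fundamental lemma of the sieve \cite[Lemma 6.3]{IK}. There is an absolute constant $s$ with this property: if we choose one residue class modulo each of some primes $p \leq z$, where $z \geq 2$, then among any $H$ consecutive integers at least
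\begin{equation} \label{eqn:fundamental}
\frac{H}{2}\prod_{p \leq z}\Bigl(1-\frac1p\Bigr) - z^s
\end{equation}
lie in none of the chosen classes.

\begin{lemma} \label{lem:sieve}
There are absolute integer constants $A \geq 4$ and $z_0 \geq 16$ such that the following holds. Let $z \geq z_0$ and $H \geq z^A$, and let $P$ be a nonzero integer with $\omega(P) \leq \sqrt z$. Consider $H$ consecutive terms of a progression $a+q\Z$ with $\gcd(a,q)=1$.
\begin{enumalph}
\item At least $H/(A\log z)$ of the terms are coprime to $P$.
\item If all terms lie in $[1,H^{3/2}]$, then at least $H/(A\log z)$ of them are both squarefree and coprime to $P$.
\end{enumalph}
\end{lemma}

\begin{proof}
A prime dividing $q$ divides no term, and any other prime $p$ divides the terms indexed by one class modulo $p$. So by \eqref{eqn:fundamental} and Mertens's theorem, if $A \geq s+1$ and $z_0$ is large, at least $c_0H/\log z$ terms have no prime factor $p \leq z$, where $c_0>0$ is absolute. The primes $p>z$ dividing $P$ remove at most $\sqrt z\,(H/z+1)$ of these terms. In (b), the squares of primes $p>z$ remove at most
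\[ \sum_{z<p \leq H^{3/4}} \Bigl(\frac{H}{p^2}+1\Bigr) \leq \frac{2H}{z}+H^{3/4} \leq \frac{3H}{z} \]
more. The total loss is $O(H/\sqrt z)$, and the result follows on enlarging $A$ and $z_0$.
\end{proof}

\section{Ideals from factorizations} \label{sec:ideals}

In this section, we describe the ideals used in both theorems. Let $n \geq 2$.

\begin{dfn}
A positive integer $m$ is \defi{admissible} for $n$ if it is squarefree and divisible by $\rad(n)$.
\end{dfn}

Let $m$ be admissible. Let $K \colonequals \Q(\theta)$ with $\theta^n=m$, and let $\tau$ be the positive real $n$th root of $m$.

\begin{lemma} \label{lem:maximal}
We have $[K:\Q]=n$ and $\calO_K=\Z[\theta]$. The elements $1,\theta,\dots,\theta^{n-1}$ are pairwise orthogonal, and $\|\theta\alpha\|=\tau\|\alpha\|$ for all $\alpha \in K_\R$.
\end{lemma}

\begin{proof}
The polynomial $x^n-m$ has discriminant $\pm n^nm^{n-1}$, and it is Eisenstein at every prime dividing this number. So it is irreducible and no prime divides the index $[\calO_K:\Z[\theta]]$. The conjugates of $\theta$ are $\tau\zeta$ with $\zeta^n=1$. They all have absolute value $\tau$, and the inner product of $\theta^i$ and $\theta^j$ is $\tau^{i+j}\sum_\zeta \zeta^{i-j}$, which vanishes for $0 \leq i<j<n$.
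\end{proof}

Now choose a factorization $m=m_0m_1\cdots m_{n-1}$ into positive integers, some of which may equal $1$. Define
\begin{equation} \label{eqn:ei}
e_i \colonequals m_im_{i+1}\cdots m_{n-2}\,\theta^i \qquad (0 \leq i \leq n-1),
\end{equation}
so that $e_{n-1}=\theta^{n-1}$. We read indices modulo $n$.

\begin{prop} \label{prop:shift}
The following statements hold.
\begin{enumalph}
\item The lattice $\frakr \colonequals \bigoplus_i \Z e_i$ is an ideal of $\calO_K$.
\item The basis $e_0,\dots,e_{n-1}$ is orthogonal, with $\|e_0\|^2 \in \Z$ and $\|e_{i+1}\|=(\tau/m_i)\|e_i\|$.
\item Let $q \geq 1$ and let $w \in \Z^n$ satisfy $m_iw_{i+1} \equiv w_i \pmod q$ for all $i$. Then
\[ \fraka \colonequals \Bigl\{\sum_i x_ie_i : x \in \Z^n,\ w \cdot x \equiv 0 \!\!\pmod q\Bigr\} \]
is an ideal of $\calO_K$.
\end{enumalph}
\end{prop}

\begin{proof}
We have $\theta e_i=m_ie_{i+1}$ for all $i$: this is clear for $i<n-1$, and $\theta e_{n-1}=m=m_{n-1}e_0$. Parts (a) and (b) now follow from Lemma \ref{lem:maximal}, since $e_0 \in \Z$. For (c), multiplication by $\theta$ takes $\sum_i x_ie_i$ to $\sum_i m_ix_ie_{i+1}$, and $\sum_i w_{i+1}m_ix_i \equiv w \cdot x \pmod q$. So $\fraka$ is stable under $\Z[\theta]=\calO_K$.
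\end{proof}

\section{Approximation in the same dimension} \label{sec:same}

In this section, we prove Theorem \ref{thm:thm1}. We first bring the lattice into the form required by Proposition \ref{prop:shift}(c), and then find suitable weights.

\subsection*{Lattices defined by one congruence}

Paz--Schnorr \cite{PS} showed that every lattice is close to a sublattice of $\Z^n$ with cyclic quotient. We adapt their construction so that every coefficient of the congruence is a unit.

\begin{lemma} \label{lem:cyclic}
Given $\Lambda$ and $\eps$ as in Theorem \textup{\ref{thm:thm1}}, one can compute in deterministic polynomial time an integer $q \geq 1$, a vector $w \in \Z^n$ with $\gcd(q,n\prod_i w_i)=1$, and a bijective $\eps$-similarity
\[ \Lambda \to \{x \in \Z^n : w \cdot x \equiv 0 \!\!\pmod q\}. \]
\end{lemma}

\begin{proof}
In this proof, coordinates are numbered $1,\dots,n$. Write the Gram matrix as $U^{\mathsf T}U$ with $U$ real and upper triangular, and identify $\Lambda$ with $U\Z^n$. The entries of $U$ can be computed to any polynomial number of bits, and $\log\|U\|$ and $\log\|U^{-1}\|$ are polynomially bounded.

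Let $Y>n\|U^{-1}\|$ be a power of $2$, to be chosen below. Form an integer matrix $B=(b_{ij})$ as follows: on and above the diagonal, take integers within $1$ of the entries of $YU$; put $b_{j+1,j}=1$ for $j<n$; and put zeros elsewhere. Then $\|B-YU\| \leq n$. Let $b_1,\dots,b_n$ be the columns of $B$. Define
\[ w_1 \colonequals 1, \qquad w_{j+1} \colonequals -\sum_{i \leq j} b_{ij}w_i \quad (1 \leq j<n), \]
so that $w \cdot b_j=0$ for $j<n$.

We claim that no $w_j$ is zero. If $w_{j+1}=0$, then $(w_1,\dots,w_j)$ is a nonzero vector in the left kernel of the leading $j \times j$ block of $B$. This block is within $n$ of $YU_j$, where $U_j$ is the leading block of $U$. But $U_j^{-1}$ is a block of $U^{-1}$, so $n\|(YU_j)^{-1}\|<1$ and the block of $B$ is invertible. This proves the claim.

Let $P \colonequals n\prod_j w_j$. Adding $t$ to the entry $b_{1n}$ does not change $w$, and it adds $t$ to $w \cdot b_n$. Take the least $t \geq 0$ for which the new value of $w \cdot b_n$ is coprime to $P$. By Lemma \ref{lem:sieve}(a), applied with modulus $1$, we have $t \leq (\log 2|P|)^{O(1)}$. This is polynomial in $\log Y$ and the length of the input. So $t$ can be found by search, and we can choose $Y$ of polynomial length such that
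\[ (n+t)\|U^{-1}\| \leq \eps Y. \]
For the modified matrix $B$, we then have $\|Bx-YUx\| \leq \eps Y\|Ux\|$ for all $x \in \R^n$. Thus $Ux \mapsto Bx$ is an $\eps$-similarity onto $B\Z^n$.

Finally, let $q \colonequals |w \cdot b_n|$, which is nonzero because it is coprime to $n$. The first standard basis vector and $b_1,\dots,b_{n-1}$ form a basis of $\Z^n$. Hence $b_1,\dots,b_{n-1}$ generate the kernel of $x \mapsto w \cdot x$, and $B\Z^n$ is the preimage of $q\Z$.
\end{proof}

\subsection*{Building the weights}

We need squarefree integers of known factorization in a given residue class and a short interval. One would like to use primes, but the possibility of an exceptional zero prevents us from bounding the time needed to find them. We use instead the product of a random factored integer and a prime.

\begin{lemma} \label{lem:weights}
Let $a,q,P$ be integers with $q,P \geq 1$ and $\gcd(a,q)=1$, and let $0<\eta \leq 1$ and $T$ be rational numbers. Put $z \colonequals \max(z_0,\lceil \log_2 P\rceil^2)$, and suppose that $T \geq (qz/\eta)^{3(A+1)}$. Then a Las Vegas algorithm finds, in expected polynomial time, a squarefree integer $d$ and its factorization such that
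\[ T \leq d \leq (1+\eta)T, \qquad d \equiv a \!\!\pmod q, \qquad \gcd(d,P)=1. \]
\end{lemma}

\begin{proof}
Let $U \colonequals T^{1/3}$ and $V \colonequals T^{2/3}$. In one trial, we sample a uniform factored integer $u \in [1,2U]$. We then sample $v$ uniformly among the integers with
\[ T \leq uv \leq (1+\eta)T \quad \text{and} \quad uv \equiv a \!\!\pmod q, \]
if there are any. We accept $d=uv$ if $u$ is squarefree, $v$ is a prime not dividing $u$, and $\gcd(uv,P)=1$. An accepted value is correct, so it suffices to bound the probability of acceptance from below.

We count accepted pairs by fixing $v$ first. By Chebyshev's estimates, there are $\gg V/\log V$ primes $v \in [V,2V]$ not dividing $qP$. (Here $\omega(qP) \leq q+\sqrt z \leq \sqrt V$, and we may assume that $z_0$ is large.) For each such $v$, the interval $[T/v,(1+\eta)T/v]$ lies in $[U/2,2U]$ and has length at least $\eta U/2$. It therefore contains $H \colonequals \lfloor \eta U/(2q)\rfloor$ consecutive terms of the progression $av^{-1} \bmod q$.

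Since $U \geq (qz/\eta)^{A+1}$, we have $H \geq \eta U/(4q) \geq z^A$ and $H^{3/2} \geq 2U$. By Lemma \ref{lem:sieve}(b), at least $H/(A\log z)$ of these terms $u$ are squarefree and coprime to $P$. They satisfy $u<v$. So there are
\[ \gg \frac{\eta T}{q\log T\log z} \]
accepted pairs with $u \geq U/2$.

For such a $u$, the number of choices for $v$ is at most $2\eta V/q+1 \leq 3\eta V/q$. Each of these pairs is thus drawn with probability at least $q/(6\eta T)$. We conclude that a trial succeeds with probability $\gg 1/(\log T\log z)$.
\end{proof}

\subsection*{Proof of theorem}

\begin{proof}[Proof of Theorem \textup{\ref{thm:thm1}}]
Apply Lemma \ref{lem:cyclic} with $\eps/4$, and renumber the coordinates of $w$ as $w_0,\dots,w_{n-1}$. Let $\eta \colonequals \eps/(8n)$ and $n_0 \colonequals \rad(n)$. We construct integers $m_0,\dots,m_{n-1}$ whose product $m$ is admissible, such that
\begin{equation} \label{eqn:mi}
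T \leq m_i \leq (1+\eta)T \quad \text{and} \quad m_i \equiv w_iw_{i+1}^{-1} \pmod q.
\end{equation}
To obtain $m_0$, apply Lemma \ref{lem:weights} with $T/n_0$ in place of $T$, the class $w_0(n_0w_1)^{-1}$, and $P=n$; then multiply the result by $n_0$. To obtain $m_i$ for $i \geq 1$, apply the same lemma with $P=m_0\cdots m_{i-1}$. At each step $P \leq (2T)^n$, so $z=O(n^2\log^2 T)$. Hence all of the hypotheses hold when $T$ is a suitable power of $2$ of polynomial length.

Part (a) now follows from Lemma \ref{lem:maximal}. For (b), the congruences in \eqref{eqn:mi} give the ideal $\fraka$ of Proposition \ref{prop:shift}(c). The geometric mean $\tau$ of the $m_i$ also lies in $[T,(1+\eta)T]$, so Proposition \ref{prop:shift}(b) gives
\[ 1-\eps/4 \leq (1+\eta)^{-n} \leq \frac{\|e_i\|}{\|e_0\|} \leq (1+\eta)^n \leq 1+\eps/4. \]
Since the $e_i$ are orthogonal, the map $x \mapsto \sum_i x_ie_i$ is an $(\eps/4)$-similarity. Composing it with the map of Lemma \ref{lem:cyclic}, we obtain an $\eps$-similarity from $\Lambda$ onto $\fraka$.
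\end{proof}

\section{A fixed sequence of fields} \label{sec:fixed}

We turn to Theorem \ref{thm:thm2}. Now $m$ is fixed, and the input is encoded in the way its factors are distributed among the weights.

\subsection*{Setup}

Let $k$ be odd. The integers $N_1 \colonequals k$, $N_2 \colonequals k+1$, and $N_3 \colonequals k+2$ are pairwise coprime. Put
\[ N \colonequals N_1N_2N_3, \qquad X \colonequals N^{21}, \qquad \eta \colonequals 2N^{-6}. \]
Let $u_1,\dots,u_{N-1}$ be the first $N-1$ primes greater than $X$. Let $p$ be the first prime greater than $X/\!\rad(N)$, and let $u_0 \colonequals p\rad(N)$. We define
\begin{equation} \label{eqn:Kk}
m \colonequals u_0u_1\cdots u_{N-1}, \qquad K_k \colonequals \Q(\sqrt[N]{m}).
\end{equation}

By a theorem of Ingham \cite{Ingham}, the interval $(x,x+x^{2/3}]$ contains a prime for all large $x$. Hence there is an absolute constant $k_0 \geq 5$ such that for $k \geq k_0$ and all $i$,
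\begin{equation} \label{eqn:ui}
X \leq u_i \leq X+N(2X)^{2/3} \leq (1+\eta)X.
\end{equation}
We suppose from now on that $k \geq k_0$. Since $N<p<X$, the integer $m$ is admissible for $N$, and section \ref{sec:ideals} applies with $N$ in place of $n$. All of these primes have size $k^{O(1)}$, so they can be found by trial division in time $k^{O(1)}$.

\subsection*{Balanced vectors}

Index the coordinates of $\R^N$ by $\Z/N\Z$. A \defi{class sum} of $x \in \R^N$ is the sum of its coordinates over one residue class modulo $N_1$, $N_2$, or $N_3$. For $J \subseteq \Z/N\Z$, let
\[ \Gamma_J \colonequals \{x \in \Z^N : \text{$x_i=0$ for $i \notin J$, and all class sums of $x$ vanish}\}. \]
We show that every such lattice occurs as the short part of an ideal.

\begin{prop} \label{prop:balanced}
Given $k$ and $J$, one can compute in deterministic time $k^{O(1)}$ an ideal $\fraka \subseteq \calO_{K_k}$, a group isomorphism $F \colon \Z^N \to \fraka$, and a positive rational number $c_1^2$ such that:
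\begin{enumalph}
\item the restriction of $F$ to $\Gamma_J$ is a $(1/N)$-similarity of scale $c_1$; and
\item $\|F(x)-F(y)\| \geq (N-1)c_1$ for all $x \in \Z^N \smallsetminus \Gamma_J$ and $y \in \Gamma_J \otimes \R$.
\end{enumalph}
\end{prop}

\begin{proof}
Identify $K_k \otimes \R$ with $\R^N$ using the orthonormal basis $\theta^i/\|\theta^i\|$. Multiplication by $\theta$ is then $\tau S$, where $S$ is the cyclic shift of coordinates. We take for $\fraka$ the product of two ideals: the first lengthens the coordinates outside $J$, and the second lengthens the vectors with a nonzero class sum.

Let $h_i \colonequals 0$ for $i \in J$ and $h_i \colonequals 1$ otherwise. The numbers $1+h_i-h_{i+1}$ lie in $\{0,1,2\}$ and add up to $N$. Divide $u_0,\dots,u_{N-1}$ into groups of these sizes, and let $m_i$ be the product of the $i$th group. Let $\frakr=\bigoplus_i \Z e_i$ be the ideal of Proposition \ref{prop:shift}.

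For $0 \leq i<N$, the number $m_0\cdots m_{i-1}$ is a product of $i+h_0-h_i \leq N$ of the $u_j$. Also $X \leq \tau \leq (1+\eta)X$ by \eqref{eqn:ui}. Therefore
\[ \frac{\|e_i\|}{\|e_0\|}=\frac{\tau^i}{m_0\cdots m_{i-1}}=X^{h_i-h_0}(1+\delta_i), \qquad |\delta_i| \leq (1+\eta)^N-1 \leq 2N\eta. \]
With $D \colonequals \diag(X^{h_i})$ and $\Delta \colonequals \diag(\delta_i)$, this says that
\begin{equation} \label{eqn:diagonal}
\sum_i x_ie_i=\|e_0\|X^{-h_0}(1+\Delta)Dx.
\end{equation}

Next, define
\[ \Pi_j \colonequals \sum_{t=0}^{N/N_j-1} S^{tN_j}, \qquad C \colonequals 1+N^2(\Pi_1+\Pi_2+\Pi_3)=\sum_{s=0}^{N-1}\kappa_sS^s. \]
The $\kappa_s$ are nonnegative integers with sum at most $1+3N^3/k \leq N^3$; in particular $\|C\| \leq N^3$. The $i$th coordinate of $\Pi_jv$ is the sum of $v$ over the class of $i$ modulo $N_j$. So $C$ is symmetric, and $v^{\mathsf T}Cv=\|v\|^2+N^2Q(v)$, where $Q(v)$ is the sum of the squares of all class sums of $v$. The eigenvalues of $C$ are thus at least $1$, whence
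\begin{equation} \label{eqn:penalty}
\|Cv\|^2 \geq \|v\|^2+N^2Q(v), \qquad \text{and $Cv=v$ if $Q(v)=0$.}
\end{equation}

Let $\xi \colonequals \sum_s \kappa_sX^{N-1-s}\theta^s$, a nonzero element of $\calO_{K_k}$. Multiplication by $\xi$ is
\[ X^{N-1}\sum_s \kappa_s(\tau/X)^sS^s=X^{N-1}(C+E), \qquad \|E\| \leq N^3 \cdot 2N\eta. \]
We put
\[ \fraka \colonequals \xi\frakr, \qquad F(x) \colonequals \xi\sum_i x_ie_i, \qquad c_1 \colonequals \|e_0\|X^{N-1-h_0}. \]
The ideal, the map, and $c_1^2$ are computed by exact arithmetic on integers of length $k^{O(1)}$. By \eqref{eqn:diagonal} we have $F=c_1(C+E)(1+\Delta)D$, and
\[ \|(C+E)(1+\Delta)-C\| \leq \|C\|\|\Delta\|+2\|E\| \leq 6N^4\eta=12N^{-2} \leq 1/N. \]
Since $\|Dx\| \leq \|CDx\|$, we conclude that for all $x \in \R^N$,
\begin{equation} \label{eqn:model}
(1-1/N)\,c_1\|CDx\| \leq \|F(x)\| \leq (1+1/N)\,c_1\|CDx\|.
\end{equation}

If $x \in \Gamma_J \otimes \R$, then $CDx=x$, and (a) follows. For (b), it is enough by \eqref{eqn:model} to show that $\|CD(x-y)\| \geq N$. If $x_i \neq 0$ for some $i \notin J$, then already $\|D(x-y)\| \geq X$. Otherwise $D(x-y)=x-y$, and $Q(x-y)=Q(x)$ is a positive integer. In both cases \eqref{eqn:penalty} gives the bound.
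\end{proof}

\subsection*{Encoding a lattice}

It remains to approximate a given lattice by one of the form $\Gamma_J$. The next two lemmas follow a familiar pattern in integer programming; compare De Loera--Onn \cite{DO}.

\begin{lemma} \label{lem:carries}
Given a basis of $\Lambda \subseteq \Z^n$, one can compute in deterministic polynomial time a homogeneous linear system in unknowns $x_1,\dots,x_n$ and some auxiliary unknowns, with coefficients in $\{0,\pm1,\pm2\}$, such that:
\begin{enumalph}
\item projection to $x$ maps the integer solutions bijectively onto $\Lambda$; and
\item in every real solution, each auxiliary unknown has absolute value at most $2\sqrt n\,\|x\|$.
\end{enumalph}
\end{lemma}

\begin{proof}
The Smith normal form describes $\Lambda$ by $n$ conditions $w \cdot x \equiv 0 \pmod q$, where $q \geq 0$ and $q=0$ means equality. When $q>0$, we reduce the entries of $w$ into $[0,q)$ and write the condition as $w \cdot x-qz=0$ with a new unknown $z$. Then $|z| \leq \sum_i |x_i| \leq \sqrt n\,\|x\|$.

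Each condition now has the form $\sum_v a_vy_v=0$, where the unknowns that occur satisfy $\sum_v |y_v| \leq 2\sqrt n\,\|x\|$. Expand $a_v=\sum_{b=0}^{\beta-1}a_{vb}2^b$ with $a_{vb} \in \{0,\pm1\}$, and let $s_b \colonequals \sum_v a_{vb}y_v$. Replace the condition by the equations
\[ s_b+g_b-2g_{b+1}=0 \qquad (0 \leq b<\beta), \]
where $g_0=g_\beta=0$ and $g_1,\dots,g_{\beta-1}$ are new unknowns. Adding these equations with weights $2^b$ recovers the condition. Conversely, if the condition holds, then they have the unique solution
\[ g_b=2^{-b}\sum_{i<b}2^is_i=-\sum_{i \geq b}2^{i-b}s_i. \]
The first expression gives $|g_b| \leq \max_i|s_i| \leq 2\sqrt n\,\|x\|$. The second shows that $g_b \in \Z$ when all $y_v \in \Z$.
\end{proof}

\begin{lemma} \label{lem:partitions}
Given $\Lambda$ and $R$ as in Theorem \textup{\ref{thm:thm2}}, one can compute in deterministic polynomial time integers $L \geq R$ and $M \geq 2L$, bounded by a polynomial in the length of the input, with the following property. For every odd $k \geq M$, one can compute in time polynomial in $k$ and the length of the input a set $J \subseteq \Z/N\Z$ and an isomorphism $\iota \colon \Lambda \to \Gamma_J$ with
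\[ 2L\|x\|^2 \leq \|\iota(x)\|^2 \leq 2L(1+1/R)\|x\|^2 \qquad \text{for all $x \in \Lambda \otimes \R$.} \]
\end{lemma}

\begin{proof}
Write the system of Lemma \ref{lem:carries} as $\sum_v a_{ev}y_v=0$, where $e$ indexes the equations and $v$ the unknowns. Let $\sigma \colonequals 2+\sum_{e,v}|a_{ev}|$, let $\nu$ be one more than the number of auxiliary unknowns, and let $L \colonequals 4n\nu\sigma R$. Put $L_v \colonequals L$ for the unknowns $x_1,\dots,x_n$ and $L_v \colonequals \sigma$ for the others.

Make $2L_v$ copies $(v,i)$ of each unknown, indexed by $i \in \Z/2L_v\Z$, and give $(v,i)$ the sign $(-1)^i$. Let $M$ be the total number of copies. We partition the copies into blocks in three ways.
\begin{itemize}
\item The blocks of the first partition are the pairs $\{(v,i),(v,i+1)\}$ with $i$ even.
\item The blocks of the second are the pairs $\{(v,i),(v,i+1)\}$ with $i$ odd.
\item The third has two blocks for each nonzero equation $e$. One contains, for every $v$, exactly $|a_{ev}|$ copies of $v$ with the sign of $a_{ev}$. The other contains the same numbers of copies with the opposite signs. There are enough copies because $L_v \geq \sigma$. Equally many positive and negative copies of each $v$ are left over, and we group them into pairs of opposite sign.
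\end{itemize}

Consider a function on the copies. It sums to zero on all blocks of the first two partitions if and only if it has the form $(v,i) \mapsto (-1)^iy_v$. It then sums to zero on all blocks of the third if and only if $(y_v)$ solves the system. So the integer functions with all block sums zero correspond bijectively to the vectors $x \in \Lambda$. The squared norm of the function attached to $x \in \Lambda \otimes \R$ is $\sum_v 2L_vy_v^2$. By Lemma \ref{lem:carries}(b), it lies between $2L\|x\|^2$ and
\[ 2L\|x\|^2+2\sigma\nu \cdot 4n\|x\|^2=2L(1+1/R)\|x\|^2. \]

The $j$th partition has at most $M \leq N_j$ blocks, so we may label them by distinct classes modulo $N_j$. By the Chinese remainder theorem, the three labels of a copy determine an element of $\Z/N\Z$. Distinct copies give distinct elements: since $L_v \geq 2$, a block of the first partition and a block of the second share at most one copy. Let $J$ be the set of these elements. For a vector supported on $J$, the class sums are the block sums together with some empty sums. This gives the isomorphism $\iota$.
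\end{proof}

\subsection*{Proof of theorem}

\begin{proof}[Proof of Theorem \textup{\ref{thm:thm2}}]
Let $L$ and $M$ be as in Lemma \ref{lem:partitions}. Choose an odd $k \geq \max(k_0,M)$ of polynomial size; since $M$ is polynomially bounded, we can do so in a way that depends only on the length of the input. Obtain $J$ and $\iota$ from that lemma, and then $\fraka$, $F$, and $c_1$ from Proposition \ref{prop:balanced}. Put $f \colonequals F \circ \iota$ and $c \colonequals c_1\sqrt{2L}$.

We have $N \geq (2L)^3$ and $L \geq R$. For nonzero $v \in \Lambda \otimes \R$, therefore,
\[ 1-\frac1R \leq 1-\frac1N \leq \frac{\|f(v)\|}{c\|v\|} \leq \Bigl(1+\frac1N\Bigr)\Bigl(1+\frac{1}{2R}\Bigr) \leq 1+\frac1R, \]
which is (a). Since $f(\Lambda)=F(\Gamma_J)$, Proposition \ref{prop:balanced}(b) shows that the distance in (b) is at least $(N-1)c/\sqrt{2L} \geq cR$.
\end{proof}

\section{Hardness} \label{sec:hard}

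We finish by applying the two theorems to the problems of section \ref{sec:background}.

\begin{corollary} \label{cor:equiv}
Let $\gamma=\gamma(n) \geq 1$ be rational and computable in time polynomial in $n$. Each of $\SVP_\gamma$, $\CVP_\gamma$, and $\SIVP_\gamma$ for lattices of rank $n \geq 2$ reduces to the same problem for ideals of rings of integers $\Z[\sqrt[n]{m}]$. The reduction is Las Vegas, runs in expected polynomial time, and makes one oracle call.
\end{corollary}

\begin{proof}
Rescale so that the squared lengths of lattice vectors are integers, and in the case of $\CVP_\gamma$ also their squared distances to the target. The square $a_0$ of the optimum is then an integer, at most $2^b$ for a known $b$ polynomial in the length of the input. Let $d$ be the denominator of $\gamma^2$, and choose $0<\eps \leq 1/10$ of polynomial length with $5\eps\gamma^22^b<1/d$.

Apply Theorem \ref{thm:thm1}, carrying the target (if any) to $K$ by linearity. Solve the problem in $\fraka$ and pull the solution back to $\Lambda$. The square $a$ of its value satisfies
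\[ a \leq \gamma^2\Bigl(\frac{1+\eps}{1-\eps}\Bigr)^2a_0 \leq \gamma^2(1+5\eps)a_0<\gamma^2a_0+\frac1d. \]
As $a-\gamma^2a_0 \in d^{-1}\Z$, we get $a \leq \gamma^2a_0$.
\end{proof}

\begin{proof}[Proof of Corollary \textup{\ref{cor:hard}}]
We may suppose that $\gamma$ is an integer. Let $(\Lambda,r)$ be an instance of $\GapSVP_{2\gamma}$ as in Theorem \ref{thm:known}. Apply Theorem \ref{thm:thm2} with an integer $R>\max(3,2\gamma r)$ of polynomial size, and put $r' \colonequals 4cr/3$. If $\lambda_1(\Lambda) \leq r$, then $\lambda_1(\fraka) \leq r'$. If $\lambda_1(\Lambda)>2\gamma r$, then
\[ \lambda_1(\fraka) \geq \min\bigl(\tfrac23c\lambda_1(\Lambda),\,cR\bigr)>\gamma r'. \]
So $(\fraka,r')$ is an instance of $\GapSVP_\gamma$ with the same answer.

For $\GapCVP$, we first arrange that the target $t$ lies in $\Lambda \otimes \Q$. If it has distance $\delta$ from this space, we replace it by its orthogonal projection and $r^2$ by $r^2-\delta^2$. This does not decrease the gap, and if $r^2-\delta^2 \leq 0$ the instance can be decided directly. The argument above then applies to the distance from $f(t)$ to $\fraka$, because $f(t)$ lies in the real span of $f(\Lambda)$.
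\end{proof}

\begin{remark} \label{rmk:disc}
Some growth of the discriminant is unavoidable in Theorem \ref{thm:thm1}. If $K$ has degree $n$ and discriminant $d_K$, then the inequality of arithmetic and geometric means and Minkowski's theorem give
\[ \sqrt n\,\Nm(\fraka)^{1/n} \leq \lambda_1(\fraka) \leq \sqrt n\,|d_K|^{1/(2n)}\Nm(\fraka)^{1/n} \]
for every ideal lattice $\fraka$; see Peikert--Rosen \cite{PR}. So the norm of an ideal determines its minimum up to the factor $|d_K|^{1/(2n)}$. Our constructions depend on a supply of totally ramified primes, and they do not apply to the cyclotomic fields used in practice.
\end{remark}

\end{document}
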